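\documentclass[10pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\DD}{\mathbb D}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spec}{\operatorname{Spec}}
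\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\pH}{{}^p\mathcal H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sW}{\mathsf W}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\title{Proper Decomposition and Semisimplicity for Rigid Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove a decomposition theorem for proper morphisms of rigid analytic spaces under a hypothesis on individual fibers. The base is any nonarchimedean field of characteristic zero, and the coefficient prime is arbitrary. The perverse direct images of the intersection complex decompose by supports on a Zariski neighborhood of each point with projective fiber, even when the nearby fibers are not algebraic. A cohomology class that is ample on this fiber satisfies relative hard Lefschetz near the point. Over discretely valued fields of residue characteristic zero, projective reduction of the fiber suffices. For projective morphisms to a proper base, we also prove that the summands are geometrically semisimple.
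\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a projective morphism of algebraic varieties, the decomposition theorem \cite{BBD} makes three assertions about the direct image of the intersection complex. It is the sum of its shifted perverse cohomology sheaves, these sheaves are sums of intermediate extensions of local systems, and the local systems are geometrically semisimple. Bhatt and Hansen conjectured the first two assertions for projective morphisms of rigid analytic spaces \cite[Conjecture 4.17]{BH}. Yang proved their conjecture over finite extensions of \(\Q_p\), obtained relative hard Lefschetz for smooth sources, and showed that the third assertion fails over an annulus \cite[Theorems 1.1, 3.1, 3.6, and 5.3]{Yang}. That proof approximates the morphism by a projective morphism of varieties, so it requires the whole family to be algebraic locally on the base.

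We replace projectivity of the morphism by a condition on one fiber at a time, and we prove the third assertion over proper bases. Let \(K\) be a complete nonarchimedean field of characteristic zero, put \(C=\widehat{\overline K}\), and let \(\ell\) be a prime, possibly equal to the residue characteristic. Perverse \(\Q_\ell\)-sheaves on quasi-compact quasi-separated (qcqs) rigid spaces are those of \cite{BH}. A projective morphism is a proper morphism with a relatively ample line bundle. An \emph{intersection complex} is the intermediate extension of a shifted \(\Q_\ell\)-local system on a smooth Zariski-locally closed subspace. We write \(\IC_X\) for the sum of the intersection complexes with constant coefficients of the irreducible components of \(X\).

\begin{definition}\label{def:pol}
Let \(S\) be a proper rigid space over a finite extension of \(K\). A \emph{polarization} of \(S\) is one of the following.
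\begin{enumerate}[label=\textup{(\Alph*)}]
\item An ample line bundle \(L\) on \((S_C)_\red\). Its class is \(c_1(L)\).
\item When \(K\) is discretely valued of residue characteristic zero: a formal model of \(S\) with an ample line bundle \(L\) on its reduced special fiber. Its class is \(\lambda^*c_1(L)\), where \(\lambda\) is the specialization morphism of \'etale sites.
\end{enumerate}
An element of \(H^2(S_C,\Q_\ell(1))\) is \emph{positive} if it is a nonzero multiple of the class of a polarization.
\end{definition}

In (B) the line bundle need not lift, and \(S\) need not be algebraic. This is the condition of projective reduction, proposed by Li as a nonarchimedean counterpart of the K\"ahler condition \cite{Li}.

A perverse sheaf on \(X\) has \emph{projective origin} if it is a direct summand of \(\bigoplus_b\pH^b(R\pi_*\Q_\ell)\) for a projective morphism \(\pi:W\to X\) with \(W\) smooth. We will see that \(\IC_X\) is of this kind.

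\begin{theorem}\label{thm:main}
Let \(f:X\to Y\) be a proper morphism of qcqs rigid spaces over \(K\). Let \(P\) be \(\IC_X\), or any perverse \(\Q_\ell\)-sheaf of projective origin, and put \(P_a=\pH^a(Rf_*P)\).
\begin{enumerate}
\item There is a Zariski-open subset \(Y'\subset Y\), containing every classical point whose fiber admits a polarization, such that each \(P_a\) is a finite direct sum of intersection complexes on every quasi-compact open subset of \(Y'\).
\item Let \(\eta\in H^2(X,\Q_\ell(1))\). The maps
\[
 \eta^a:P_{-a}\longrightarrow P_a(a)\qquad(a\ge0)
\]
are isomorphisms on a Zariski-open subset containing every classical point \(y\) for which \(\eta\) is positive on \(X_y\).
\item If some \(\eta\) is positive on the fibers over all classical points, then \(Rf_*P\simeq\bigoplus_aP_a[-a]\), and each \(P_a\) is a finite direct sum of intersection complexes on \(Y\).
\end{enumerate}
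\end{theorem}

Yang's theorem is the case of (iii) in which \(K/\Q_p\) is finite, \(P=\IC_X\), and \(\eta\) is the class of a relatively ample line bundle. Our proof does not use it. Already over \(\Q_p\), Theorem~\ref{thm:main} applies to degenerations whose very general fiber is not algebraic (Example~\ref{ex:nonalg}). Part (i) becomes false if the fiber is only assumed to be a proper scheme with projective normalization (Example~\ref{ex:hopf}).

\begin{theorem}\label{thm:ss}
In Theorem~\ref{thm:main}, suppose that \(f\) is projective and that \(Y\) is proper over \(K\). Then every \(P_a\) is semisimple on \(Y_C\).
\end{theorem}

No algebraicity or polarization is required of \(Y\). Properness of \(Y\) cannot be omitted, by Yang's example, and projectivity of \(f\) cannot be weakened to local projectivity (Example~\ref{ex:unipotent}).

To prove Theorem~\ref{thm:main}, we degenerate the morphism near a point \(y\) to a morphism of algebraic varieties. In case (A) we use Verdier's deformation to the normal cone of \(y\) \cite{Verdier}, and in case (B) a formal model. Nearby cycles then give a perverse \(t\)-exact functor that detects isomorphisms near \(y\). The total space of the degeneration is not algebraic. After resolution, however, a torus torsor over it maps smoothly to a toric variety. This equips the nearby cycles of the constant sheaf with the structure of a polarized mixed Hodge module, and Saito's theory applies using only an ample line bundle on the special fiber. The decomposition by supports comes from an orthogonal decomposition for the resulting polarization.

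The positivity argument on the special fiber is due to Saito and Deligne \cite{Sai88}; see also \cite{GN}. The map to a toric variety is the usual description of a logarithmic structure by a toric stack \cite{Olsson}. When \(Y\) is a point and \(X\) is smooth, case (B) of (ii) amounts to log hard Lefschetz in characteristic zero, known by work of Nakkajima and Fujisawa--Nakayama \cite{FN} and applied to rigid spaces by Achinger \cite{Achinger}. Nearby cycles along an analytic function were developed by Zhou \cite{Zhou}. From \cite{Yang} we take the splitting criterion of Section~\ref{sec:formal} and the idea of reaching the residue characteristic from an auxiliary prime through Betti cohomology.

One would like to allow projective reduction over \(p\)-adic fields as well. We do not prove this; Section~\ref{sec:questions} describes the obstacles.

Section~\ref{sec:spec} constructs the specialization and proves the Hodge-theoretic statements. Theorems~\ref{thm:main} and~\ref{thm:ss} are proved in Sections~\ref{sec:dec} and~\ref{sec:ss}. Section~\ref{sec:ex} contains the examples.

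\section{Specialization and Hodge modules}\label{sec:spec}

\subsection{Coefficients and splitting criteria}\label{sec:formal}

For a qcqs rigid space \(S\), put \(D(S)=D^b_{\mathrm{zc}}(S,\Z_\ell)[1/\ell]\). For a variety, \(D(S)\) is the usual constructible category. The support of a complex is the Zariski closure of the set where its stalk is nonzero.

We use the following results of \cite{BH}, which hold for every \(\ell\). Proper pushforward preserves constructibility and commutes with base change (Theorems 3.10, 3.15, and 3.36). For an affinoid algebra \(A\), analytification is a perverse \(t\)-exact equivalence between the constructible categories of \(\Spec A\) and \(\Spa A\) (Proposition 3.7, Lemma 3.34, Theorems 4.2 and 4.11). It commutes with pushforward along morphisms of \(A\)-schemes of finite type (Proposition 3.16). These operations and the perverse \(t\)-structure are compatible with extension of \(K\).

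A constructible \(\Z_\ell\)-complex is a compatible system of \(\Z/\ell^n\)-complexes \cite[Remark 3.33]{BH}. Functors and natural isomorphisms that commute with reduction of finite coefficients therefore extend to \(\Z_\ell\) and \(\Q_\ell\). Perverse \(t\)-exactness of such a functor can be checked over \(\F_\ell\). Indeed, a perverse \(\Q_\ell\)-sheaf has a torsion-free perverse lattice, and these lattices are exactly the \(\Z_\ell\)-complexes with perverse reduction.

A formally smooth local homomorphism of excellent rings is regular \cite{Andre}. Thus smooth morphisms of affinoids, or of affine formal schemes of finite type over \(k[[t]]\), induce regular morphisms of spectra, to which regular base change \cite[Exp.~XIV]{ILO} applies. Resolution of singularities for rigid spaces and formal schemes with boundary is provided by \cite[Theorems 1.1.3, 1.1.6, 1.1.11, and 1.1.13]{Temkin}. We abbreviate ``strict normal crossings'' to snc.

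We will also need Deligne's criterion \cite{Del94}: if \(F\in D(S)\) and \(\eta:F\to F(1)[2]\) induces isomorphisms \(\eta^a:\pH^{-a}F\to\pH^aF(a)\) for all \(a\ge0\), then \(F\simeq\bigoplus_a\pH^a(F)[-a]\).

\begin{lemma}[Huber {\cite[Theorem 3.6]{Hub98}}]\label{lem:tube}
Let \(S\) be a quasi-compact separated rigid space over \(C\), let \(s_1,\ldots,s_m\in\cO(S)\), and let \(\ell\) be invertible in the residue field. For all sufficiently small \(\varepsilon\in|C^\times|\), restriction from \(\{\max|s_i|\le\varepsilon\}\) to \(\{s_1=\cdots=s_m=0\}\) is an isomorphism on cohomology with coefficients in \(\F_\ell\), hence also in \(\Z/\ell^n\) and \(\Q_\ell\).
\end{lemma}

For a perverse sheaf \(P\) on \(S\) and a closed immersion \(i:Z\hookrightarrow S\), put
\[
 I_Z(P)=\ker\bigl(P\to i_*\pH^0(i^*P)\bigr),\qquad J_Z(P)=i_*\pH^0(i^!P).
\]
Then \(P/I_Z(P)\) is the largest quotient, and \(J_Z(P)\) the largest subobject, supported on \(Z\). Both are additive functors of \(P\) and commute with open restriction. We say that \(P\) \emph{splits along} \(Z\) if \(I_Z(P)\oplus J_Z(P)\to P\) is an isomorphism. This property passes to direct summands. It holds exactly when \(P\) is the sum of an object supported on \(Z\) and an object with no nonzero subobject or quotient supported on \(Z\). Compare \cite[Lemma 2.2 and Corollary 2.3]{Yang}.

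\begin{lemma}\label{lem:split}
Let \(P\) be a perverse sheaf on a qcqs rigid space \(S\).
\begin{enumerate}
\item If \(P\) splits along \(Z\) and \(Z'\), then it splits along \(Z\cap Z'\).
\item There are finitely many Zariski-closed subsets \(Z_e\subset S\) such that \(P\) is a finite direct sum of intersection complexes on any quasi-compact open over which it splits along all the \(Z_e\).
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), write \(P=I_ZP\oplus I_{Z'}J_ZP\oplus J_{Z'}J_ZP\). The last summand is supported on \(Z\cap Z'\), and the other two have no nonzero subobject or quotient supported there.

For (ii), choose \(S=Z_d\supset\cdots\supset Z_{-1}=\varnothing\) such that each reduced stratum \(Z_e\setminus Z_{e-1}\) is smooth of pure dimension \(e\) or empty, and \(P\) has lisse cohomology on it. Where \(P\) splits along all \(Z_e\), it is the sum of the objects \(I_{Z_{e-1}}J_{Z_e}P\). Such an object is supported on \(Z_e\) and has no nonzero subobject or quotient supported on \(Z_{e-1}\). On the stratum it is perverse and a summand of a lisse complex, hence a shifted local system.
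\end{proof}

\subsection{Nearby cycles}\label{sec:nearby}

Let \(k\) be algebraically closed of characteristic zero. Let \(A\) be a \(k\)-algebra of finite type, a \(k\)-affinoid algebra (for nonarchimedean \(k\)), or an algebra topologically of finite type over \(k[[t]]\). In the first two cases choose \(t\in A\). The scheme \(S=\Spec A\) is excellent. Let \(i:S_0\hookrightarrow S\) be the zero locus of \(t\), and \(j:S^\times\hookrightarrow S\) its complement. Perversity on all three schemes refers to the dimension of closures in \(S\). For a complex \(F\) with finite coefficients on \(S^\times\), put
\begin{equation}\label{eq:psi}
 \psi(F)=\varinjlim_d\,i^*Rj_*\rho_{d*}\rho_d^*F,
\end{equation}
where \(\rho_d\) is the cover of \(S^\times\) obtained by adjoining \(t^{1/d}\). This functor commutes with proper pushforward, regular base change, and reduction of coefficients. By Gabber's affine Lefschetz theorem and duality \cite[Exp.~XV, XVII]{ILO}, the functors \(Rj_*\) and \(j_!\) are perverse \(t\)-exact, and \(Rj_*\) has finite cohomological dimension.

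\begin{lemma}\label{lem:nearby}
For every prime \(\ell\), the functor \(\psi\) preserves bounded constructible complexes, and \(\psi[-1]\) is perverse \(t\)-exact. A constructible \(\Q_\ell\)-complex \(F\) has \(\psi(F)=0\) if and only if the closure in \(S\) of its support is disjoint from \(S_0\).
\end{lemma}
\begin{proof}
\noindent\emph{Step 1. Constructibility.}
The argument is that of \cite[Proposition 3.1]{Zhou}. A constructible sheaf has a right resolution by finite sums of finite pushforwards of constant sheaves, so it suffices to treat \(\F_\ell\) on proper \(S\)-schemes. Resolution and induction on dimension reduce us to a regular scheme on which the divisor of \(t\) has snc support. There absolute purity shows that the cohomology sheaves of \(\psi(\F_\ell)\) are finite and locally constant on the strata.

\smallskip\noindent\emph{Step 2. Perversity.}
We follow \cite[4.4.2]{BBD}. Let \(F\) be a perverse \(\F_\ell\)-sheaf, and let \(B_d\) be the \(d\)-th term of \eqref{eq:psi}. Exactness of \(j_!\) and \(Rj_*\) gives \(B_d\in{}^pD^{[-1,0]}\). If \(\gamma\) generates \(\widehat\Z(1)\), then \(B_d\) is the fiber of \(\gamma^d-1\) on \(\psi(F)\). The finitely many nonzero sheaves \(\pH^a\psi(F)\) have finite automorphism groups, so \(\gamma^d\) acts trivially on them for some \(d\). For this \(d\) there are exact sequences
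\[
 0\longrightarrow\pH^{a-1}\psi(F)\longrightarrow\pH^aB_d\longrightarrow\pH^a\psi(F)\longrightarrow0.
\]
Thus \(\pH^a\psi(F)\ne0\) forces both \(a\) and \(a+1\) to lie in \([-1,0]\), so \(a=-1\).

\smallskip\noindent\emph{Step 3. Nonvanishing.}
Replace \(S\) by the reduced closure of the support of \(F\). We must show that \(\psi(F)\ne0\) if \(S_0\ne\varnothing\). Let \(\zeta\) be a geometric generic point of \(S_0\). The strict localization of \(S\) at \(\zeta\) has dimension one. Inverting \(t\) on it gives a nonempty finite product of fraction fields of strictly henselian discrete valuation rings of residue characteristic zero. Adjoining all roots of \(t\) turns this into a finite product of algebraically closed fields. Hence \(\psi(F)_\zeta\) is a nonempty finite direct sum of stalks of \(F\) at generic points of \(S\). This holds compatibly at all finite levels, and therefore rationally. These stalks are nonzero.
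\end{proof}

We use two global versions of \(\psi\), corresponding to the two kinds of polarization.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item Let \(\cS\) be a rigid space over \(k=C\) with a function \(t\), zero locus \(\cS_0\), and complement \(\cS^\times\). For restrictions to \(\cS^\times\) of constructible complexes on \(\cS\), define \(\psi\) by \eqref{eq:psi}.
\item Let \(\cS\) be a flat formal scheme of finite type over \(k[[t]]\), with special fiber \(\cS_0\) and rigid generic fiber \(\cS^\times\). Define \(\psi\) by \eqref{eq:psi}, with \(R\lambda_*\) in place of \(i^*Rj_*\).
\end{enumerate}
On an affinoid, respectively affine, open subset with ring \(A\), these agree with the functor for \(\Spec A\), by \cite[Proposition 3.16]{BH}, respectively \cite[Theorem 3.5.13]{Hub96}. So Lemma~\ref{lem:nearby} applies to them, and they commute with pullback by morphisms that are smooth along the special fiber. In case (B), dimensions in \(\Spec A\) exceed rigid dimensions by one, so \(\psi\) itself is \(t\)-exact.

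Both functors commute with proper pushforward, by \cite[Lemma 2.12(2)]{Zhou}, which allows every \(\ell\), and by functoriality of \(\lambda\). They are also compatible with cup products, by naturality of the projection formula. In case (A), \(\psi\) carries cup product with a class on \(\cS\) to cup product with its restriction to \(\cS_0\). In case (B), it carries cup product with \(\lambda^*\theta\) to cup product with \(\theta\).

\subsection{Hodge modules on monomial varieties}

We use algebraic mixed Hodge modules over \(\mathbf C\), with Saito's sign conventions \cite{Sai88,Sai90}, and write \(\gr\) for the graded pieces of the weight filtration. A mixed Hodge module \(M\) with a morphism \(N:M\to M(-1)\) is \emph{monodromy-pure of weight} \(w\) if
\[
 N^c:\gr_{w+c}M\xrightarrow{\ \sim\ }(\gr_{w-c}M)(-c)\qquad(c\ge0).
\]
It is \emph{polarized} by an isomorphism \(Q:M\to\DD M(-w)\) if \(N\) is skew-adjoint for \(Q\) and \(Q(\cdot,N^c\cdot)\) polarizes the primitive part \(\ker N^{c+1}\subset\gr_{w+c}M\) for each \(c\ge0\).

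\begin{lemma}\label{lem:pure}
Let \(\varphi:M\to M'\) commute with \(N\), where \(M\) and \(M'\) are monodromy-pure of weights \(w\) and \(w'\). If \(w'=w\), the kernel and cokernel of \(\varphi\) are monodromy-pure of weight \(w\). If \(w'<w\), then \(\varphi=0\).
\end{lemma}
\begin{proof}
The functor \(\gr\) is exact and faithful. If \(w'=w\), then \(N^c\) identifies \(\gr_{w+c}\varphi\) with a twist of \(\gr_{w-c}\varphi\), which proves the first claim. If \(w'<w\), then \(N^{c+1}\) is injective on \(\gr_{w+c}M'\). Hence \(\gr\varphi\) kills the primitive parts, which generate \(\gr M\) under \(N\).
\end{proof}

\begin{theorem}[Saito]\label{thm:saito}
Let \(g\) be a projective morphism of complex varieties, and \(\theta\) the class of a relatively ample line bundle. Let \((M,N,Q)\) be polarized and monodromy-pure of weight \(w\) on the source. Then \(H^ag_*M\) is monodromy-pure of weight \(w+a\). For \(a\ge0\), the map \(\theta^a:H^{-a}g_*M\to H^ag_*M(a)\) is an isomorphism, and the pairing induced by \(Q\) and \(\theta^a\) polarizes \(\ker\theta^{a+1}\subset H^{-a}g_*M\), up to sign.
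\end{theorem}
\begin{proof}
This is the argument of \cite[5.3.4--5.3.5]{Sai88}. We recall it to make clear that \(M\) need not come from a total space. The weight spectral sequence with \(E_1\)-terms \(H^ag_*\gr_{w+c}M\) degenerates at \(E_2\), with \(E_2\)-terms \(\gr_{w+c+a}H^ag_*M\) \cite[Proposition 2.15]{Sai90}. The direct image theorem \cite[Th\'eor\`eme 5.3.1]{Sai88}, applied to the primitive parts of \(\gr M\), makes \(E_1\) a polarized bigraded Lefschetz module for \(N\) and \(\theta\). The differential \(d_1\) commutes with both operators. It is self-adjoint up to sign, because \(Q\) is defined on \(M\) and \(g_*\) commutes with duality. Decompose by strict supports and pass to their general points. By \cite[Proposition 4.2.2]{Sai88}, the cohomology of such a differential is again a polarized bigraded Lefschetz module, which is the assertion.
\end{proof}

For a smooth space \(W\) with an snc divisor \(D\), let \(D^{(s)}\) be the disjoint union of the \(s\)-fold intersections of its components, with \(D^{(0)}=W\), and let \(j:W\setminus D\hookrightarrow W\). Let \(\cC_\bullet(W,D)\) be the diagram
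\[
 \cC_!=j_!\Q_\ell\ \longrightarrow\
 \cC_1=[\Q_{\ell,W}\to\Q_{\ell,D^{(1)}}]\ \longrightarrow\
 \cC_0=\Q_{\ell,W}\ \longrightarrow\
 \cC_*=Rj_*\Q_\ell,
\]
where \(\cC_1\) lies in degrees \(0\) and \(1\). It is defined for any coefficients and commutes with smooth pullback. Its terms become perverse after the shift \([\dim W]\).

Given integers \(e_1,\ldots,e_r\ge0\), let \(V=\A^r\times\Gm\) have coordinates \(x_1,\ldots,x_r,u\) over \(k\), and put
\[
 h=u\prod_ix_i^{e_i},\qquad V_0=h^{-1}(0)_\red,\qquad\Delta=\bigcup_{e_i=0}\{x_i=0\}.
\]
The torus \(T=\Gm^r\) acts by \(x_i\mapsto a_ix_i\) and \(u\mapsto u\prod a_i^{-e_i}\), preserving \(h\).

\begin{definition}
A \emph{monomial structure} on a \(k\)-variety \(\sW\) of pure dimension \(n\) consists of such integers, a \(T\)-torsor \(q:\mathsf T\to\sW\), and a smooth equivariant morphism \(\alpha:\mathsf T\to V_0\). The relative dimension of \(\alpha\) is then \(n\).
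\end{definition}

For a \(T\)-equivariant perverse sheaf \(G\) on \(V\), put \(M(G)=\pH^{-r}(Rq_*\alpha^*\psi_h(G)[n-1])\). Over an open subset where the torsor is trivial, equivariance shows that the perverse sheaf \(\alpha^*\psi_h(G)[n-1]\) has the form \(q^*F[r]\), with \(F\) perverse. Since \(T\) is connected, \(Rq_*q^*F\) has \(F\) as its lowest perverse cohomology sheaf, in degree zero. Adjunction therefore gives an isomorphism
\begin{equation}\label{eq:descent}
 q^*M(G)[r]\xrightarrow{\ \sim\ }\alpha^*\psi_h(G)[n-1].
\end{equation}
In particular, \(G\mapsto M(G)\) is exact. Applying it to \(\cC_\bullet(V,\Delta)[r+1]\) gives a diagram \(M_\bullet\) of perverse sheaves
\[
 M_!\longrightarrow M_1\longrightarrow M_0\longrightarrow M_*.
\]

\begin{proposition}\label{prop:hodge}
Let \(\sW\) have a monomial structure. Let \(\pi:\sW\to\sX\) and \(f:\sX\to\sY\) be projective morphisms of \(k\)-varieties, and put \(g=f\pi\). Set \(H^a=\pH^a(Rg_*M_0)\) and
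\[
 I^a=\im\bigl(\pH^a(Rg_*M_!)\to H^a\bigr),\qquad
 J^a=\ker\bigl(H^a\to\pH^a(Rg_*M_*)\bigr).
\]
\begin{enumerate}
\item Each \(\pH^b(R\pi_*M_0)\) satisfies relative hard Lefschetz for \(f\) and any \(f\)-ample line bundle.
\item The image of \(\pH^a(Rg_*M_1)\) in \(H^a\) equals \(I^a\).
\item Let \(\theta\) be the class of a \(g\)-ample line bundle, and \(\mathsf U\subset\sY\) the largest open subset on which \(\theta^a:I^{-a}\to I^a(a)\) is an isomorphism for all \(a\ge0\). Then \(\mathsf U\) is independent of \(\ell\), and \(H^a=I^a\oplus J^a\) on \(\mathsf U\) for all \(a\).
\end{enumerate}
\end{proposition}
\begin{proof}
\noindent\emph{Step 1. Pass to Hodge modules.}
The data descend to a countable algebraically closed subfield of \(k\), which embeds in \(\mathbf C\). All the constructions commute with extension of algebraically closed fields, so we may take \(k=\mathbf C\). By comparison with the classical topology \cite[\S6.1]{BBD}, the sheaves and maps in the statement are obtained by extension of scalars from the same constructions with \(\Q\)-coefficients. This proves that \(\mathsf U\) is independent of \(\ell\), and lets us work over \(\Q\).

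The diagram \(\cC_\bullet(V,\Delta)[r+1]\) underlies a diagram of mixed Hodge modules. The weight filtration of its first term has graded pieces \(G_s=\Q^H_{\Delta^{(s)}}[r+1-s]\) for \(s\ge0\), and the second term is the quotient that retains \(G_0\) and \(G_1\). The definition of \(M(G)\) and the map \eqref{eq:descent} make sense for these modules, and \eqref{eq:descent} remains an isomorphism because it is one on perverse sheaves. For the same reason \(H^0q_*q^*\) is the identity, so \(q^*[r]\) is fully faithful on mixed Hodge modules.

\smallskip\noindent\emph{Step 2. Descend the polarization.}
The module \(G_s\) is polarized of weight \(r+1-s\), and \(h\) vanishes on no component of its support. By the definition of polarized Hodge modules \cite[5.1.6, 5.2.10]{Sai88}, its nearby cycles are polarized and monodromy-pure of weight \(r-s\). Here \(N\) is the logarithm of the unipotent part of monodromy, and the pairing comes from the compatibility of nearby cycles with duality \cite[Proposition 2.6]{Sai90}.

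Shifted smooth pullback raises weights by the relative dimension and commutes with duality up to twist. It preserves polarizations, and detects them when the morphism is surjective, since polarizations can be tested on the generic variations of Hodge structure \cite[Theorem 3.21 and its proof]{Sai90}. By \eqref{eq:descent} and full faithfulness, \(N\) and the pairing descend to \(\sW\). They make \(M(G_s)\) polarized and monodromy-pure of weight \(n-s\).

On \(V\), the maps \(j_!\Q^H\to\Q^H\) and \(\Q^H\to j_*\Q^H\) are dual to each other. The same descent therefore gives \(M_*\simeq\DD M_!(-n)\), in such a way that the pairing on \(M_0=M(G_0)\) identifies \(M_0\to M_*\) with the dual of \(M_!\to M_0\).

\smallskip\noindent\emph{Step 3. Prove \textup{(i)}.}
By Theorem~\ref{thm:saito} for \(\pi\), the Lefschetz decomposition expresses \(H^b\pi_*M_0\) as a sum of Tate twists of polarized monodromy-pure modules. Apply the same theorem for \(f\) to each summand.

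\smallskip\noindent\emph{Step 4. Prove \textup{(ii)}.}
We adapt the weight argument of \cite[\S8.2]{HodgeIII}. The module \(M_!\) has an \(N\)-stable filtration with graded pieces \(M(G_s)\). It gives a spectral sequence
\[
 E_1^{s,a-s}=H^ag_*M(G_s)\ \Longrightarrow\ H^ag_*M_!
\]
whose differentials commute with \(N\). By Theorem~\ref{thm:saito}, \(E_1^{s,b}\) is monodromy-pure of weight \(n+b\), and by Lemma~\ref{lem:pure} so is \(E_2^{s,b}\). Every later differential decreases \(b\), so it vanishes by the same lemma. Thus
\[
 I^a=E_\infty^{0,a}=\ker\bigl(d_1:H^a\to H^{a+1}g_*M(G_1)\bigr).
\]
This kernel is the image of \(H^ag_*M_1\). We have also shown that \(I^a\) is monodromy-pure of weight \(n+a\).

\smallskip\noindent\emph{Step 5. Prove \textup{(iii)}.}
Restrict to \(\mathsf U\). By Step 2, \(J^a\) is the kernel of the composite
\begin{equation}\label{eq:perp}
 H^a\xrightarrow{\ \sim\ }\DD H^{-a}(-n)\longrightarrow\DD I^{-a}(-n).
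\end{equation}
It suffices to show that \eqref{eq:perp} restricts to an isomorphism on \(I^a\), and this can be checked after applying \(\gr\). The submodule \(\bigoplus_a\gr I^a\subset\bigoplus_a\gr H^a\) satisfies hard Lefschetz for \(N\) by Step 4, and for \(\theta\) by the definition of \(\mathsf U\). It therefore has a Lefschetz decomposition for the two operators, whose primitive parts are Hodge submodules of those of \(\bigoplus_a\gr H^a\). The latter are polarized, and a polarization is nondegenerate on every Hodge submodule. Orthogonality of the Lefschetz decomposition now shows that the pairing is nondegenerate on \(\bigoplus_a\gr I^a\), as required.
\end{proof}

\subsection{Specialization at a polarized fiber}\label{sec:construction}

Let \(f:X\to Y\) be proper, let \(y\) be a classical point, and fix a polarization of \(X_y\). The local assertions to be proved say that certain canonical morphisms of perverse sheaves are isomorphisms near \(y\). They are unaffected by extending \(K\), restricting to a neighborhood of \(y\), or composing \(f\) with a closed immersion.

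We therefore assume that \(Y=\B^m\) is a closed unit polydisc with coordinates \(y_1,\ldots,y_m\) and origin \(y\). In case (A) we take \(K=k=C\). In case (B) we take \(K=k((t))\), with \(k\) algebraically closed. To \emph{shrink} \(Y\) is to pass to a small concentric polydisc and rescale. Put \(\Omega=\{y\}\) in case (A), and let \(\Omega\) be the whole shrunken polydisc in case (B).

For a variety \(\mathsf S\) projective over \(\sY=\A^m_k\), define \(\kappa:S_0\to\mathsf S\) as follows. In case (A), \(S_0\subset\mathsf S^\an\) is the inverse image of the unit polydisc and \(\kappa\) is the natural map. In case (B), \(\kappa\) is the identity. The functor \(\kappa^*\) is \(t\)-exact and commutes with proper pushforward.

Given a functor \(\Psi:D(S)\to D(S_0)\), we say that a class \(\eta\) on \(S\) \emph{specializes} to a class \(\theta\) on \(\mathsf S\) if \(\Psi\) carries cup product with \(\eta\) to cup product with \(\kappa^*\theta\).

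\begin{proposition}\label{prop:spec}
Let \(\pi:W\to X\) be projective, with \(W\) smooth of pure dimension \(n\), and let \(D\subset W\) be an snc divisor. After shrinking \(Y\), there are projective morphisms \(\sW\to\sX\to\sY\), again written \(\pi\) and \(f\), a monomial structure on \(\sW\), and line bundles \(L_W\) on \(\sW\) and \(L_X\) on \(\sX\), both ample over \(\sY\). These data are independent of \(\ell\). For every \(\ell\) there are \(t\)-exact functors \(\Psi:D(S)\to D(S_0)\), for \(S=W,X,Y\), with the following properties.
\begin{enumerate}
\item They commute with \(R\pi_*\) and \(Rf_*\).
\item For \(F\in D(Y)\), one has \(\Psi F=0\) if and only if the support of \(F\) is disjoint from \(\Omega\).
\item There is an isomorphism of diagrams \(\Psi(\cC_\bullet(W,D)[n])\simeq\kappa^*M_\bullet\).
\end{enumerate}
The shrinking can also be chosen to ensure the following.
\begin{enumerate}[resume]
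\item Given a class \(\eta\) on \(X\) that restricts on \(X_{y,C}\) to the class of the polarization, some class on \(X\) specializes to \(c_1(L_X)\) and agrees over \(C\) with a nonzero multiple of \(\eta\).
\item Given a prime \(\ell_0\) invertible in the residue field, some \(\ell_0\)-adic class on \(W\) specializes to \(c_1(L_W)\).
\end{enumerate}
\end{proposition}
\begin{proof}
\noindent\emph{Step 1. The degeneration in case \textup{(A)}.}
Let \(t\) be the coordinate of \(\B^1\). Blow up \(W\times\B^1\) along the ideal \((t,y_1,\ldots,y_m)\), and resolve the boundary formed by \(t=0\) and the inverse image of \(D\). We obtain a sequence of blow-ups \(\overline\cW\to W\times\B^1\) with centers over \(t=0\), such that \(\overline\cW\) is smooth and the boundary has snc support. It has a relatively ample line bundle \(\mathcal N\) that is trivial where \(t\ne0\).

The space \(\overline\cW\) maps to the blow-up of \(Y\times\B^1\) at the origin. Its reduced fiber \(\overline\sW\) over that origin is projective over \((X_y)_\red\). If \(H\) is a \(\pi\)-ample line bundle and \(L\) is the polarization, then
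\[
 L_W=(\mathcal N\otimes H^{\otimes b})|_{\overline\sW}\otimes L^{\otimes c}
\]
is ample on \(\overline\sW\) for \(c\gg b\gg0\). By GAGA, \(\overline\sW\to(X_y)_\red\times\PP^m\to\PP^m\) are morphisms of projective varieties, where \(\PP^m\) is the exceptional divisor. Let \(\sW\to\sX\to\sY\) be their restrictions to the affine space with coordinates \(v_i=y_i/t\), and let \(L_X\) be the pullback of \(L\). Then \(\sW^\an\) is the reduced zero locus of \(t\) in the open subset of \(\overline\cW\) where \(t\) generates \((t,y_1,\ldots,y_m)\).

Let \(\cY=\B^1\times\B^m\) be the affinoid chart of the blow-up with coordinates \((t,v)\). It maps to \(Y\) by \(\mu(t,v)=tv\). Put \(\cX=X\times_Y\cY\), and let \(\cW\subset\overline\cW\) be the inverse image of \(\cY\). The reduced zero loci of \(t\) in \(\cW,\cX,\cY\) are \(W_0,X_0,Y_0\). Where \(t\ne0\), the map \(\mu\) is smooth of relative dimension one, and \(\cW\to\cX\to\cY\) is the base change of \(W\to X\to Y\).

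Define \(\Psi=\psi\mu^*\) on all three spaces. It is \(t\)-exact because \(\mu^*[1]\), restricted to \(t\ne0\), and \(\psi[-1]\) are. Property (i) follows from proper base change and Section~\ref{sec:nearby}. If \(y\) lies outside the support of \(F\), then \(\mu^*F\) vanishes near \(t=0\). Otherwise flatness of \(\mu\) shows that the support of \(\mu^*F\) on \(\cY^\times\) contains \(\{v=0,\ t\ne0\}\), whose closure meets \(t=0\). Lemma~\ref{lem:nearby} gives (ii).

A class \(\eta\) as in (iv) pulls back to a class on \(\cX\) whose restriction to \(X_0\) is \(\kappa^*c_1(L_X)\). This proves (iv). In the same way, \(b\,c_1(H)+c\,\pi^*\eta\) specializes to \(c_1(L_W)\), since \(c_1(\mathcal N)\) vanishes where \(t\ne0\). For \(\ell=\ell_0\), Lemma~\ref{lem:tube} provides such an \(\eta\) once \(Y\) has been shrunk at the outset. This proves (v).

\smallskip\noindent\emph{Step 2. The degeneration in case \textup{(B)}.}
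Choose a formal model \(\cX'\to\widehat\A^m\) of \(f\). It is proper \cite{Lut}. Let \(\cS'\subset\cX'\) be the closure of \(X_y\), and let \((\cS,L)\) be the polarization. Choose an admissible blow-up \(\cS_1\to\cS\) dominating \(\cS'\), and then an admissible blow-up \(\cS_2\to\cS'\) dominating \(\cS_1\) \cite{BL}. The two tautological line bundles are trivial on the generic fiber. A suitable product of their powers with a power of \(L\) is ample on the reduced special fiber of \(\cS_2\), and its class is a positive multiple of the given one. Extend the blow-up \(\cS_2\to\cS'\) to \(\cX'\) by lifting its ideal. We may thus assume that \(\cS'=\cS\).

The ideal \(\mathcal J\) of \(\cS\) in \(\cX'\) is the \(t\)-saturation of \((y_1,\ldots,y_m)\), so \(t^c\mathcal J\subset(y_1,\ldots,y_m)\) for some \(c\). For \(d>c\), shrink \(Y\) by the substitution \(y_i=t^dv_i\). Let \(\cY\) be the formal affine space with coordinates \(v\), and let \(\cX\) be the base change of \(\cX'\) to \(\cY\), modulo \(t\)-torsion. Then \(\mathcal J\cO_\cX\subset t\cO_\cX\). The reduced special fiber \(\sX\) is therefore closed in \(\cS_0\times\A^m\), and \(L\) pulls back to a line bundle \(L_X\) ample over \(\sY\).

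Embed \(W\) in \(\PP(\cE)\) for a coherent sheaf \(\cE\) on \(X\), extend \(\cE\) to \(\cX\), and take the closure of \(W\). Blow up the closures of the components of \(D\), and resolve the boundary that they form with the special fiber. The generic fiber is unchanged. This gives a regular model \(\cW\), projective over \(\cX\), whose boundary has snc support. Let \(\sW\) be its reduced special fiber, and let \(L_W\) be any line bundle on \(\sW\) ample over \(\sY\).

Put \(\Psi=\psi\). Exactness and (i) were noted in Section~\ref{sec:nearby}. Since \(t\) lies in the Jacobson radical of \(\cO(\cY)\), Lemma~\ref{lem:nearby} gives (ii). The classes \(\lambda^*c_1(L_X)\) and \(\lambda^*c_1(L_W)\) specialize to \(c_1(L_X)\) and \(c_1(L_W)\), which proves (v). The first of them agrees with a nonzero multiple of \(\eta\) on \(X_{y,C}\). It does so on all of \(X_C\) when \(d\) is large, by Lemma~\ref{lem:tube}. This proves (iv).

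\smallskip\noindent\emph{Step 3. The monomial structure.}
In case (B) put \(\overline\cW=\cW\). In both cases let \(E_1,\ldots,E_r\) be the components of the boundary of \(\overline\cW\), and write \(\operatorname{div}(t)=\sum e_iE_i\). The components with \(e_i=0\) are those coming from \(D\). Let \(q:\cT\to\overline\cW\) be the \(T\)-torsor of generators \(\epsilon_i\) of the line bundles \(\cO(E_i)\). On \(\cT\), write the canonical section of \(\cO(E_i)\) as \(x_i\epsilon_i\). Then \(t=u\prod x_i^{e_i}\) for a unique unit \(u\). These functions define an equivariant morphism \(\alpha:\cT\to V\) with \(h\circ\alpha=t\).

We claim that \(\alpha\) is smooth along \(t=0\), as a morphism to \(V^\an\) or to the \(h\)-adic completion of \(V\). At a \(k\)-point \(z\) with \(t(z)=0\), both completed local rings are power series rings over \(k\), so it suffices to prove surjectivity on Zariski tangent spaces. Put \(\Sigma=\{i:x_i(z)=0\}\). Some \(i\in\Sigma\) has \(e_i>0\). Hence the vector fields \(x_i\partial_{x_i}-e_iu\partial_u\) of the action span \(\partial_u\) and all \(\partial_{x_j}\) with \(j\notin\Sigma\) at \(\alpha(z)\). These directions lie in the image by equivariance. The differentials \(dx_i\) for \(i\in\Sigma\) are independent at \(z\) by the snc condition, and the claim follows.

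Restrict \(q\) and \(\alpha\) to \(\sW\). In case (A) the restrictions are algebraic, by GAGA for the line bundles \(\cO(E_i)\), their sections, and the trivialization of \(\cO(\sum e_iE_i)\) on \(\overline\sW\). The inverse image of \(V_0\) under a smooth morphism is reduced, so the restricted map \(\mathsf T\to V_0\) is a base change of \(\alpha\) and is smooth. This is the monomial structure.

\smallskip\noindent\emph{Step 4. Identify the nearby cycles.}
Restrict \(\cT\) to \(\cW\). On \(\cT^\times\), the inverse images of \(D\) and \(\Delta\) coincide. Compatibility of \(\cC_\bullet\) and \(\psi\) with smooth pullback, applied to \(q\) and to \(\alpha\), gives
\[
 q^*\Psi\bigl(\cC_\bullet(W,D)\bigr)\simeq\kappa^*\alpha^*\psi_h\bigl(\cC_\bullet(V,\Delta)\bigr)
\]
with finite coefficients, compatibly with reduction. Apply \(Rq_*\), which commutes with \(\kappa^*\), and only then pass to \(\Q_\ell\) on the quasi-compact space \(W_0\). The result is
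\[
 Rq_*q^*\Psi\bigl(\cC_\bullet(W,D)[n]\bigr)\simeq\kappa^*Rq_*\alpha^*\psi_h\bigl(\cC_\bullet(V,\Delta)\bigr)[n].
\]
The zeroth perverse cohomology of the right side is \(\kappa^*M_\bullet\). For a perverse sheaf \(F\) on \(W_0\), the unit \(F\to\pH^0(Rq_*q^*F)\) is an isomorphism. Indeed, on an affinoid or affine open that trivializes the torsor, comparison with schemes gives \(Rq_*q^*F\simeq F\otimes R\Gamma(T,\Q_\ell)\). This proves (iii).
\end{proof}

By \(t\)-exactness and (ii), a morphism \(\varphi\) of perverse sheaves on \(Y\) is an isomorphism near \(\Omega\) if and only if \(\Psi\varphi\) is an isomorphism.

\section{Proper decomposition}\label{sec:dec}

In Sections~\ref{sec:hl} and~\ref{sec:boundary}, the morphism \(f:X\to Y\) is proper, \(y\in Y\) is a classical point, and \(\pi:W\to X\) is projective with \(W\) smooth of pure dimension \(n\). We put \(g=f\pi\). In the proofs we make the reductions of Section~\ref{sec:construction}.

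\subsection{Relative hard Lefschetz}\label{sec:hl}

\begin{proposition}\label{prop:hl}
Let \(P=\pH^b(R\pi_*\Q_\ell[n])\), and let \(\eta\in H^2(X,\Q_\ell(1))\) be positive on \(X_y\). Then \(\eta^a:\pH^{-a}(Rf_*P)\to\pH^a(Rf_*P)(a)\) is an isomorphism near \(y\) for all \(a\ge0\).
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:spec} with \(D=\varnothing\). The assertion depends only on \(\eta_C\) up to a nonzero scalar, so by (iv) we may assume that \(\eta\) specializes to \(c_1(L_X)\). By (i) and (iii), \(\Psi P\simeq\kappa^*\pH^b(R\pi_*M_0)\). Thus \(\Psi(\eta^a)\) is the pullback under \(\kappa\) of the Lefschetz map for \(\pH^b(R\pi_*M_0)\) and \(L_X\). This is an isomorphism by Proposition~\ref{prop:hodge}(i).
\end{proof}

\subsection{Splitting along closed subsets}\label{sec:boundary}

In the next statement, no class on \(X\) is given. When \(\ell\) is the residue characteristic, Lemma~\ref{lem:tube} does not provide one, and we use an auxiliary prime.

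\begin{proposition}\label{prop:support}
Suppose that \(X_y\) admits a polarization, and put \(P_a=\pH^a(Rg_*\Q_\ell[n])\).
\begin{enumerate}
\item For every Zariski-closed \(Z\subset Y\), the sheaf \(P_a\) splits along \(Z\) near \(y\).
\item For every snc divisor \(D\subset W\), the sequence
\[
 \pH^a\bigl(Rg_*\cC_!(W,D)[n]\bigr)\longrightarrow P_a\longrightarrow\pH^a\bigl(Rg_*\Q_{\ell,D^{(1)}}[n]\bigr)
\]
is exact near \(y\).
\end{enumerate}
\end{proposition}
\begin{proof}
In (ii), the kernel of the second map is the image of \(\pH^a(Rg_*\cC_1[n])\), and it contains the image of the first map. This inclusion becomes an equality after applying \(\Psi\), by Propositions~\ref{prop:spec}(iii) and~\ref{prop:hodge}(ii). It remains to prove (i).

\smallskip\noindent\emph{Step 1. Reduce to a principal snc divisor.}
By Lemma~\ref{lem:split}(i), we may assume that \(Z\) is the zero locus of one function \(s\) on the polydisc \(Y\). Components of \(W\) on which \(s\) vanishes contribute summands supported on \(Z\), and we discard them. A sequence of blow-ups with smooth centers then gives the divisor of \(s\) snc support.

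For one such blow-up \(\sigma\), with center \(S\) of codimension \(c\), the powers of the class of the exceptional divisor, taken with supports, define a morphism
\[
 \Q_{\ell,W}\oplus\bigoplus_{i=1}^{c-1}\Q_{\ell,S}(-i)[-2i]\longrightarrow R\sigma_*\Q_\ell.
\]
It is an isomorphism by proper base change. Since splitting passes to direct summands, we may assume that \(D=g^{-1}(Z)_\red\) is an snc divisor.

\smallskip\noindent\emph{Step 2. Specialize the two subobjects.}
Choose a prime \(\ell_0\) invertible in the residue field and apply Proposition~\ref{prop:spec} to \((W,D)\). For \(j:Y\setminus Z\hookrightarrow Y\), we have
\[
 Rg_*\cC_!=j_!j^*Rg_*\Q_\ell,\qquad Rg_*\cC_*=Rj_*j^*Rg_*\Q_\ell.
\]
The functors \(j_!j^*\) and \(Rj_*j^*\) are \(t\)-exact, because \(j\) comes from an affine open immersion into \(\Spec\cO(Y)\). Moreover, \(I_Z(P_a)\) is the image of \(j_!j^*P_a\to P_a\), and \(J_Z(P_a)\) is the kernel of \(P_a\to Rj_*j^*P_a\). In the notation of Proposition~\ref{prop:hodge}, we obtain for every \(\ell\)
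\begin{equation}\label{eq:IJ}
 \Psi P_a=\kappa^*H^a,\qquad\Psi I_Z(P_a)=\kappa^*I^a,\qquad\Psi J_Z(P_a)=\kappa^*J^a.
\end{equation}

\smallskip\noindent\emph{Step 3. Use the auxiliary prime.}
Take \(\ell=\ell_0\), and let \(\theta_W\) be a class on \(W\) that specializes to \(\theta=c_1(L_W)\). Proposition~\ref{prop:hodge}(i), applied to the identity of \(\sW\) followed by \(g\), shows that \(\theta^a:H^{-a}\to H^a(a)\) is an isomorphism. Hence \(\theta_W^a:P_{-a}\to P_a(a)\) is an isomorphism near \(\Omega\). Since \(I_Z\) is a functor that commutes with open restriction, \(\theta_W^a:I_Z(P_{-a})\to I_Z(P_a)(a)\) is also an isomorphism near \(\Omega\). By \eqref{eq:IJ}, the map \(\theta^a:I^{-a}\to I^a(a)\) becomes an isomorphism under \(\kappa^*\). Therefore \(\kappa\) maps \(Y_0\) into the open set \(\mathsf U\) of Proposition~\ref{prop:hodge}(iii).

\smallskip\noindent\emph{Step 4. Return to an arbitrary prime.}
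The set \(\mathsf U\) is independent of \(\ell\), so \(\kappa^*H^a=\kappa^*I^a\oplus\kappa^*J^a\) for every \(\ell\). By \eqref{eq:IJ}, \(\Psi\) turns \(I_Z(P_a)\oplus J_Z(P_a)\to P_a\) into an isomorphism. This map is therefore an isomorphism near \(y\).
\end{proof}

\subsection{Singular sources and global splitting}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\noindent\emph{Step 1. Sheaves of projective origin.}
Let \(\pi:W\to X\) be projective, with \(W\) smooth of pure dimension \(n\). Apply Propositions~\ref{prop:hl} and~\ref{prop:support} to the identity of \(W\) followed by \(\pi\), using the class of a \(\pi\)-ample line bundle. They apply at all classical points of \(X\), and a nonempty Zariski-closed subset has a classical point. So their conclusions hold on all of \(X\). By Deligne's criterion, \(R\pi_*\Q_\ell[n]\) is the sum of its shifted perverse cohomology sheaves, and these split along every closed subset.

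In particular, let \(\pi\) be a resolution of a reduced irreducible component of \(X\), and let \(Z\) be the singular locus of that component. The summand \(I_Z(\pH^0(R\pi_*\Q_\ell[n]))\) is the intersection complex of the component. Thus \(\IC_X\) has projective origin.

\smallskip\noindent\emph{Step 2. The local assertions.}
Let \(P\) have projective origin. Lefschetz maps are natural in \(P\), so Proposition~\ref{prop:hl} holds for \(P\). Removing the supports of the kernels and cokernels of the maps \(\eta^a\) gives the open subset in (ii).

By Step 1, \(P\) is a direct summand of a finite sum of shifts of complexes \(R\pi_*\Q_\ell\). Hence \(P_a\) is a direct summand of a finite sum of sheaves \(\pH^b(R(f\pi)_*\Q_\ell)\). By Proposition~\ref{prop:support}(i), it splits along each closed subset near each classical point whose fiber admits a polarization. For each \(a\), take the finitely many subsets \(Z_e\) of Lemma~\ref{lem:split}(ii). Let \(Y'\) be the complement of the supports of the kernels and cokernels of all the maps \(I_{Z_e}(P_a)\oplus J_{Z_e}(P_a)\to P_a\). This subset satisfies (i).

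\smallskip\noindent\emph{Step 3. The global assertion.}
Under the hypothesis of (iii), both Zariski-open subsets contain all classical points, so they equal \(Y\). Deligne's criterion gives the derived splitting.
\end{proof}

When \(Y\) is a point, part (ii) is hard Lefschetz for the intersection cohomology of a proper space with projective reduction over a discretely valued field of residue characteristic zero. When \(Y\) is a curve, part (i) gives a local invariant cycle theorem.

\begin{corollary}\label{cor:lict}
Let \(f:X\to Y\) be proper, with \(X\) smooth and \(Y\) a smooth affinoid curve. Let \(y\) be a classical point such that \(X_y\) admits a polarization and \(f\) is smooth over \(j:Y\setminus\{y\}\hookrightarrow Y\). Then \(R^bf_*\Q_\ell\to j_*j^*R^bf_*\Q_\ell\) is surjective for all \(b\) and all \(\ell\).
\end{corollary}
\begin{proof}
Put \(F=Rf_*\Q_\ell\). Perverse sheaves on a curve lie in ordinary degrees \(-1\) and \(0\), so there are exact sequences
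\[
 0\longrightarrow\cH^0(\pH^bF)\longrightarrow R^bf_*\Q_\ell\longrightarrow\cH^{-1}(\pH^{b+1}F)\longrightarrow0.
\]
By Theorem~\ref{thm:main}(i), near \(y\) the sheaf \(\pH^{b+1}F\) is the sum of \((j_*j^*R^bf_*\Q_\ell)[1]\) and a sheaf supported at \(y\). This identifies the last term with \(j_*j^*R^bf_*\Q_\ell\).
\end{proof}

\section{Semisimplicity over a proper base}\label{sec:ss}

In this section \(K=C\), and \(\pi_1\) is the fundamental group classifying finite \'etale covers. Two kinds of morphisms between connected rigid spaces preserve connectedness of such covers, and so induce surjections on \(\pi_1\). The first is the inclusion of a dense Zariski-open subset of a normal space, by Bartenwerfer's extension theorem for bounded functions; see \cite[\S2]{Hansen}. The second is a proper morphism \(\beta\) with \(\beta_*\cO=\cO\).

\subsection{Generic monodromy}

\begin{lemma}\label{lem:monodromy}
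Let \(S\) be a reduced irreducible proper rigid space, and let \(g:W\to S\) be projective. Let \(S^\circ\subset S\) be a smooth dense Zariski-open subset over which \(g\) is smooth. Then each local system \(R^bg_*\Q_\ell|_{S^\circ}\) is semisimple.
\end{lemma}
\begin{proof}
\noindent\emph{Step 1. Map a proper space to a Hilbert scheme.}
Embed \(W\) in \(\PP(\cE)\), with \(\cE\) coherent on \(S\). Shrinking \(S^\circ\) does not change the monodromy group, so assume that \(\cE\) is locally free of rank \(e\) there. The fibers over \(S^\circ\) have a common Hilbert polynomial \(\chi\). Let \(\mathsf H\) be the corresponding Hilbert scheme of \(\PP^{e-1}\). For large \(d\), it is a closed subscheme of the Grassmannian \(\mathsf G\) of quotients of \(\Sym^dC^e\) of rank \(\chi(d)\).

On \(S_1=\PP(\cE^{\oplus e})\) there is a tautological map \(\tau:\cE(-1)\to\cO^{\oplus e}\). Let \(S_1^\circ\) be the locus over \(S^\circ\) where \(\tau\) is invertible. It is Zariski-open in \(S_1\) and dense in the projective bundle \(S_1|_{S^\circ}\). Over \(S_1^\circ\), the map \(\tau\) identifies the pullback of \(W\) with a flat family in \(\PP^{e-1}\). By relative GAGA \cite{Conrad}, this family is classified by a morphism \(S_1^\circ\to\mathsf H^\an\).

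Put \(\mathcal K=\ker(\Sym^d\cE\to g_*\cO_W(d))\), and let \(\mathcal Q\) be the cokernel of the map \(\mathcal K(-d)\to\Sym^d\cO^{\oplus e}\) induced by \(\tau\) on \(S_1\). On \(S_1^\circ\), it is the quotient that defines the classifying map to \(\mathsf G^\an\). Consider the closed subspace of \(S_1\times\mathsf G^\an\) where the universal quotient factors through \(\mathcal Q\). It is proper over \(C\), because \(S\) is, and over \(S_1^\circ\) it is the graph of the classifying map. Let \(S_2\) be the normalization of the irreducible component containing this graph. Then \(S_2\) is normal, connected, and proper. It contains \(S_1^\circ\) as a dense Zariski-open subset, and the classifying map extends to \(S_2\to\mathsf H^\an\).

\smallskip\noindent\emph{Step 2. Compare the monodromy groups.}
By GAGA, the Stein factorization of this map has the form \(S_2\xrightarrow{\beta}\mathsf B^\an\to\mathsf H^\an\), for a connected normal projective variety \(\mathsf B\). Let \(\mathsf B^\circ\) be the nonempty open subset where both \(\mathsf B\) and the universal family are smooth. The \(b\)-th cohomology of this family is a semisimple local system \(\mathbb V\) on \(\mathsf B^\circ\), by Deligne's theorem \cite[Th\'eor\`eme 4.2.6]{HodgeII} and comparison with the classical topology.

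Put \(U=S_1^\circ\cap\beta^{-1}(\mathsf B^{\circ,\an})\). Each of the maps \(U\to S^\circ\) and \(U\to\mathsf B^{\circ,\an}\) is a composite of morphisms of the two kinds above. Analytification also preserves connectedness. Hence \(\pi_1(U)\) surjects onto both \(\pi_1(S^\circ)\) and \(\pi_1(\mathsf B^\circ)\). By proper base change, \(R^bg_*\Q_\ell\) and \(\mathbb V\) have isomorphic pullbacks to \(U\). They therefore have the same monodromy group, and the lemma follows.
\end{proof}

\subsection{Summands with smaller support}

\begin{proof}[Proof of Theorem~\ref{thm:ss}]
As in the proof of Theorem~\ref{thm:main}, it suffices to treat \(P_a=\pH^a(Rg_*\Q_\ell[n])\), where \(g:W\to Y\) is projective and \(W\) is smooth and connected of dimension \(n\). We use induction on \(n\), the case \(n=0\) being clear.

Let \(S=g(W)\), with its reduced structure. By generic smoothness \cite[Theorem 2.29]{BH}, there is a nowhere dense closed \(Z\subset S\) such that \(S\setminus Z\) is smooth and \(g\) is smooth over it. Principalize \(g^{-1}(Z)\). The constant sheaf on \(W\) is a direct summand of the direct image of the constant sheaf on the new space, so we may assume that \(D=g^{-1}(Z)_\red\) is an snc divisor.

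By Proposition~\ref{prop:support}(i), \(P_a=I_Z(P_a)\oplus J_Z(P_a)\). The first summand is the intermediate extension of a shift of one of the local systems of Lemma~\ref{lem:monodromy}, so it is semisimple.

The derived splitting gives a morphism \(Rg_*\Q_\ell[n]\to J_Z(P_a)[-a]\) that induces the projection on \(\pH^a\). Its composite with \(Rg_*\cC_!(W,D)[n]\to Rg_*\Q_\ell[n]\) is zero, because the source is extended by zero from \(Y\setminus Z\) and the target is supported on \(Z\). Thus the image of \(\pH^a(Rg_*\cC_![n])\) in \(P_a\) meets \(J_Z(P_a)\) trivially. Proposition~\ref{prop:support}(ii) now gives a monomorphism
\[
 J_Z(P_a)\hookrightarrow\pH^a\bigl(Rg_*\Q_{\ell,D^{(1)}}[n]\bigr).
\]
The space \(D^{(1)}\) is smooth of dimension \(n-1\) and projective over \(Y\). The target is therefore semisimple by induction, and so is \(J_Z(P_a)\).
\end{proof}

\section{Examples and further remarks}\label{sec:ex}

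\subsection{Degenerations and monodromy}

The following spaces are defined over any \(K\); we compute over \(C\). Fix \(q\in K\) with \(0<|q|<1\), and put \(E=\Gm^\an/q^\Z\). Let \(B\) be the disc \(|w|\le|q|\), and let \(\mathcal A\to B\) be the Tate curve with parameter \(w\). Its total space is smooth and its central fiber \(\mathcal A_0\) is a nodal cubic. It carries an action of \(\Gm^\an\) and a \(\Z\)-covering \(\widetilde{\mathcal A}\to\mathcal A\), whose fiber over \(w\ne0\) is \(\Gm^\an\to\Gm^\an/w^\Z\).

\begin{example}\label{ex:nonalg}
Let \(X=(\widetilde{\mathcal A}\times E)/\Z\), where the generator acts on \(E\) by translation by \(1+w\). The morphism \(X\to B\) is proper and has the singular projective fiber \(\mathcal A_0\times E\) at the origin, so Theorem~\ref{thm:main} applies there. For \(w\ne0\), the fiber is the quotient of \((\Gm^\an)^2\) by the lattice generated by \((w,1+w)\) and \((1,q)\). If it is algebraic, it is an abelian surface, and its projection to \(\Gm^\an/w^\Z\) splits up to isogeny. Such a splitting lifts to \(x\mapsto(x^a,x^c)\) with \(a\ne0\), and forces \(w^c=(1+w)^aq^b\) for some integer \(b\). These equations have only countably many solutions. Thus \(X\to B\) has nonalgebraic fibers in every neighborhood of the origin.
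\end{example}

\begin{example}\label{ex:hopf}
This is the rigid form of Kodaira's degeneration of Hopf surfaces; compare \cite{Clemens}. Let
\[
 f:X=(\A^2\setminus\{0\})^\an\times^{\Gm^\an}\mathcal A\longrightarrow B.
\]
The space \(X\) is a locally trivial bundle over \(\PP^1\) with fiber \(\mathcal A\), so \(X\) is smooth and \(f\) is proper. The central fiber \(X_0\) is a Zariski-locally trivial bundle of nodal cubics. It is a proper scheme whose normalization is a ruled surface. The other fibers are the Hopf surfaces \((\A^2\setminus\{0\})^\an/w^\Z\). Their \(\Z\)-covering shows that, on the punctured disc, \(R^2f_*\Q_\ell=0\) and \(R^3f_*\Q_\ell\) is constant of rank one.

Let \(\xi\) be the pullback to \(X\) of the hyperplane class of \(\PP^1\), and let \(j\) be the inclusion of the punctured disc. The composite
\[
 R^1f_*\Q_\ell(-1)\xrightarrow{\ \xi\ }R^3f_*\Q_\ell\longrightarrow j_*j^*R^3f_*\Q_\ell
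\]
is zero, because \(\xi\) vanishes on the Hopf surfaces. The \(\Z\)-covering of \(X_0\) gives a class that generates \(H^1\) of every nodal cubic in the bundle. The Leray spectral sequence for \(X_0\to\PP^1\) then gives \(H^3(X_0)=\xi\cup H^1(X_0)\). So the second arrow vanishes at the origin, where its target is nonzero. The conclusions of Corollary~\ref{cor:lict} and Theorem~\ref{thm:main}(i) therefore fail at this algebraic, nonprojective fiber.
\end{example}

\begin{example}\label{ex:unipotent}
Let \(\Z\) act on \(\Gm^\an\times E\times E\) by \((z,a,b)\mapsto(qz,a+b,b)\). The quotient is smooth, proper, and locally projective over \(E=\Gm^\an/q^\Z\). Its first cohomology local system has nontrivial unipotent monodromy, so Theorem~\ref{thm:ss} fails for locally projective morphisms. Similarly, the Hopf fibration of \cite[\S4.5]{BH} has projective fibers and a direct image that does not split, so the global class in Theorem~\ref{thm:main}(iii) cannot be dispensed with.
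\end{example}

\subsection{Further questions}\label{sec:questions}

It is natural to ask whether Theorem~\ref{thm:main} holds for fibers with projective reduction over every \(K\), at least for \(\ell\) invertible in the residue field. Over a \(p\)-adic field our argument meets three obstacles. Resolution of formal models is not available. Step 3 of Lemma~\ref{lem:nearby} uses the absence of wild inertia. Most seriously, Proposition~\ref{prop:hodge} would be needed in characteristic \(p\), and when \(\sY\) is a point its first assertion contains Kato's log hard Lefschetz conjecture for strictly semistable log varieties, discussed in \cite{Achinger}. We also leave open the case of projective reduction over nondiscretely valued fields of residue characteristic zero, and whether Theorem~\ref{thm:ss} holds when projectivity of \(f\) is replaced by the hypothesis of Theorem~\ref{thm:main}(iii).

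\end{document}
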